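\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BT}{\mathbb T}
\newcommand{\BE}{\mathbb E}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Continuous densities and counting of addresses]{Continuous densities and counting of addresses\\ for linear iterated function systems with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu_\la$ be the law of $\sum_{j\ge1}\e_j\la^j$, where the $\e_j$ are independent fair binary digits. We show that $\widehat\mu_\la$ is integrable for every rational $\la\in[0.64,1)$, and for all $\la\in(2/\pi,1)$ outside a set of Hausdorff dimension zero. For both classes of parameters, continuity of the density was previously known only above $1/\sqrt2$, where $\mu_\la$ is a convolution of two square integrable densities.

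It follows that the number of $n$-prefixes of addresses of \emph{every} interior point is asymptotic to a positive multiple of $(2\la)^n$. It also follows that the gaps between sums of distinct powers of $1/\la$ tend to zero, which takes the Erd\H os--Jo\'o--Komornik problem past $\sqrt2$. We obtain similar asymptotics for expansions with deleted digits, where the attractor may have holes.

The main tool is a sharp bound for integrals of the products $\prod_j\ph(\la^j\xi)$, with $\la$ fixed and $\ph$ an arbitrary positive Lipschitz periodic function.
\end{abstract}

\maketitle

\section{Two digits: an overview}

Throughout, $\be=1/\la$. Let $\la\in(1/2,1)$ and consider the iterated function system (IFS)
\[
f_0(x)=\la x,\qquad f_1(x)=\la(x+1).
\]
Its attractor is $I_\la=[0,\la/(1-\la)]$. An \emph{address} of $x$ is a 0-1 sequence with $x=\sum_{j\ge1}\e_j\la^j$. Let $N_n(x)$ be the number of words of length $n$ which begin some address of $x$.

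\begin{thm}\cite{EJK,FS}\label{thm:ejk}
If $\la>g=(\sqrt5-1)/2$, then each interior point $x$ of $I_\la$ has $2^{\aleph_0}$ addresses, and $\liminf_n\frac1n\log N_n(x)>0$.
\end{thm}

Sidorov \cite{Sid} studied such questions for general linear IFSs. He proved that if there is a proper overlap and there are no holes, then the points with fewer than $2^{\aleph_0}$ addresses form a set of less than full dimension. He asked what happens in the presence of holes.

One would like to know the true size of $N_n(x)$. Its mean over $I_\la$ is $(2\la)^n$, and its dependence on $x$ is governed by the \emph{Bernoulli convolution} $\mu_\la$, the law of $\sum\e_j\la^j$ with independent fair digits; see \cite{Kem}.

\begin{thm}\cite{Sh}\label{thm:sh}
Outside a set of $\la$ of Hausdorff dimension zero, $\mu_\la$ has a density in $L^s$ for all $s<\infty$ if $\la>1/2$, and a continuous density if $\la>1/\sqrt2$.
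\end{thm}

Rational parameters have been treated very recently by Cheng, Fang, Ma and Zhang. For algebraic parameters, and for related work of Kittle and Kogler, Cohen and Hokanson, see \cite{CFMZ2} and the references there.

\begin{thm}\cite{CFMZ}\label{thm:cfmz}
If $\la\in(1/2,1)$ is rational, then $\mu_\la$ has a density in $L^s$ for all $s<\infty$.
\end{thm}

For statements about every $x$ one needs continuity. In both settings it is obtained by writing $\mu_\la$ as a convolution of two scaled copies of $\mu_{\la^2}$. This cannot work below $1/\sqrt2$, where $\mu_{\la^2}$ is singular.

The same obstacle appears in a problem from \cite{EJK}: for which $\be$ do the gaps between consecutive sums of distinct nonnegative powers of $\be$ tend to zero? Feng \cite{Feng} showed that they do if $\be<\sqrt2$ and $\be^2$ is not a Pisot number.

Our aim is to pass this obstacle by estimating $\int|\widehat\mu_\la|$ directly. If the factors of $|\widehat\mu_\la(\xi)|=\prod_j|\cos\pi\la^j\xi|$ were independent, the integral would converge for $\la>\int_0^1|\cos\pi t|\,dt=2/\pi$. Baker, Koivusalo, Troscheit and Zhang \cite{BKTZ} obtained this threshold for a random model, in which a new contraction ratio is drawn at each step. We show that the bound predicted by independence also holds for fixed $\la$. The general results are Theorems~\ref{thm:short}, \ref{thm:generic}, \ref{thm:rational} and~\ref{thm:digits}, and the conclusions for two digits are collected in Theorem~\ref{thm:main}. We do not settle continuity for $\la\in(1/2,2/\pi]$.

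We write $\BT=\BR/\BZ$, and $\|t\|$ is the distance from $t$ to $\BZ$. The letter $K$ denotes constants depending only on $\la$, on the periodic function under discussion and on any subscripts.

\section{Frequency side: an analogue of Shmerkin's theorem}

Let $\la\in(0,1)$ and let $\ph:\BT\to(0,1]$ be Lipschitz. For a sequence $\theta=(\theta_j)_{j\ge0}$ in $\BT$ put
\[
w_n(\theta,\xi)=\prod_{j=0}^{n-1}\ph(\theta_j+\be^j\xi),\qquad
Z_n(\theta)=\be^n\int_0^1w_n(\theta,\xi)\,d\xi .
\]
Call $\kappa>0$ \emph{admissible} for $\ph$ if there is an integer $C\ge1$ with the following property: for infinitely many $k$, and all $\theta$, the mean of $w_k(\theta,\cdot)$ over any interval of length at least $\be^{Ck}$ is at most $\kappa^k$. Means over such long intervals are easy to estimate. We show that they control the mean over $[0,1]$.

We need Shmerkin's inverse theorem. Let $N=\ell D$ and $\Gamma=2^{-N}\BZ\cap[0,1)$. Say that $U\subset\Gamma$ has \emph{branching numbers} $(R_i)_{0\le i<\ell}$ if, after a translation modulo 1, each dyadic interval of length $2^{-iD}$ which meets $U$ contains exactly $R_i$ dyadic intervals of length $2^{-(i+1)D}$ which meet $U$. Norms of finitely supported measures are $\ell^s$ norms.

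\begin{thm}\cite[Theorem~2.1]{Sh}\label{thm:inv}
Given $s>1$, $\e>0$ and $D_0$, there exist an integer $D\ge D_0$ and $\e'>0$ such that the following holds for large $\ell$. If $\mu,\nu$ are probability measures on $\Gamma$ with $\|\mu*\nu\|_s\ge2^{-\e'N}\|\mu\|_s$, then there are subsets $U,V$ of their respective supports, with branching numbers $(R_i')$ and $(R_i'')$, such that
\begin{enumerate}
\item $\|\mu|_U\|_s\ge2^{-\e N}\|\mu\|_s$, and $\mu(y)\le2\mu(y')$ for $y,y'\in U$;
\item $\nu(V)\ge2^{-\e N}$;
\item for each $i$, either $R_i''=1$ or $R_i'\ge2^{(1-\e)D}$.
\end{enumerate}
\end{thm}

We shall verify the hypothesis for convolution on $\BR$. Reduction modulo 1 can only increase $\|\mu*\nu\|_s$.

\begin{thm}\label{thm:short}
If $\kappa$ is admissible for $\ph$, then
\[
\sup_\theta Z_n(\theta)\le e^{o(n)}\max(1,\be\kappa)^n .
\]
\end{thm}

The proof adapts the scheme of \cite{Sh}. The role of the self-similar measure is played by the function $Z_k$ on the torus $\BT^k$, restricted to a long line segment.

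\begin{proof}
\emph{Step 1: submultiplicativity.} Since $\log\ph$ is Lipschitz, $w_n(\theta,\cdot)$ varies by a factor at most $K$ on intervals of length $\la^n$. Let $\sigma$ be the shift and $v=(\be^j)_{j\ge0}$. If $2^{-N}\le\la^n$, then splitting $[0,1)$ at the points of $\Gamma=2^{-N}\BZ\cap[0,1)$ gives
\begin{equation}\label{eq:sub}
\begin{gathered}
Z_{n+k}(\theta)\le K\sum_{x\in\Gamma}w_n(\theta,x)\,Z_k(\sigma^n\theta+\be^nxv),\\
W(\theta):=\sum_{x\in\Gamma}w_n(\theta,x)\le K2^N\la^nZ_n(\theta).
\end{gathered}
\end{equation}
We take norms of functions of $\theta$ with respect to Haar measure, under which $(\theta_0,\dots,\theta_{n-1})$ and $\sigma^n\theta$ are independent. Using the least possible $N$ and Minkowski's inequality, we get $\|Z_{n+k}\|_s\le K\|Z_n\|_s\|Z_k\|_s$ for $1\le s\le\infty$. Hence the limits
\[
\tau_s=\lim_n\tfrac1n\log\|Z_n\|_s
\]
exist. Put $\tau=\tau_\infty$. Moving each $\theta_j$ by at most $\de$ changes $Z_n$ by a factor at most $e^{K\de n}$, so $\tau_s\ge\tau-K\de+s^{-1}\log\de$. Thus $\tau_s\to\tau$ as $s\to\infty$.

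We assume $\tau>0$ and have to show that $\tau\le\log(\be\kappa)$. Fix a small $\e>0$ and a finite $s>1$ with $\tau_s>\tau-\e$. Take $D$ from Theorem~\ref{thm:inv}, with $D_0$ large in terms of $\e$, $\ph$ and $\la$. Let $k\to\infty$ along the sequence in the definition of admissibility, put $n=Ck$, and let $N=\ell D$ be the least multiple of $D$ with $2^N\ge\be^n$.

\emph{Step 2: a convolution which does not flatten.} Put $\nu_\theta(x)=w_n(\theta,x)/W(\theta)$ for $x\in\Gamma$. By \eqref{eq:sub},
\[
\|Z_{n+k}\|_s^s\le K^s\int W(\theta)^s\,\Big\|\sum_x\nu_\theta(x)Z_k(\cdot+\be^nxv)\Big\|_s^s\,d\theta .
\]
The left side is $e^{s\tau_sn+o(n)}\|Z_k\|_s^s$, and the inner norm is at most $\|Z_k\|_s$. So the $\theta$ with $W(\theta)<e^{(\tau-2\e)n}$ make a negligible contribution. As $\|W\|_s\le e^{\tau_sn+o(n)}$, we can fix $\theta$ such that, with $\nu=\nu_\theta$,
\begin{equation}\label{eq:theta}
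W(\theta)\ge e^{(\tau-2\e)n},\qquad
\Big\|\sum_x\nu(x)Z_k(\cdot+\be^nxv)\Big\|_s\ge e^{-o(n)}\|Z_k\|_s .
\end{equation}

For $\omega\in\BT^k$ and $y\in2^{-N}\BZ$ put $G_\omega(y)=Z_k(\omega-\be^nyv)$, and let $F_\omega=G_\omega1_\Gamma$. On $\Gamma$, the function $\nu*G_\omega$ is the sum of $\nu*F_\omega$ and a translate of $\nu*F_{\omega+\be^nv}$. By \eqref{eq:theta} and the invariance of Haar measure,
\[
\int\|\nu*F_\omega\|_s^s\,d\omega\ge e^{-o(n)}2^N\|Z_k\|_s^s,\qquad
\int\|F_\omega\|_s^s\,d\omega=2^N\|Z_k\|_s^s .
\]
Therefore some $F=F_\omega$ satisfies
\begin{equation}\label{eq:F}
\|F\|_s^s\ge\|\nu*F\|_s^s\ge e^{-o(n)}\big(\|F\|_s^s+2^N\|Z_k\|_s^s\big).
\end{equation}
Now $F(y)$ is $\be^k$ times the integral of $w_k(\omega,\cdot)$ over $[-\be^ny,1-\be^ny]$. These intervals lie in $[-\be^n,1]$ and have multiplicity at most $2^D+1$. Admissibility gives
\begin{equation}\label{eq:F1}
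\|F\|_1\le K_D\,2^N(\be\kappa)^k .
\end{equation}
By \eqref{eq:F}, Theorem~\ref{thm:inv} applies to $F/\|F\|_1$ and $\nu$. Let $U,V$ be the resulting sets, and let $I=\{i:R_i''>1\}$.

\emph{Step 3: $V$ branches at most scales.} Put $L=D/\log_2\be$ and $n_i=\lfloor iL\rfloor$, and let
\[
w^{(i)}(\xi)=\prod_{n_i\le j<n_{i+1}}\ph(\theta_j+\be^j\xi).
\]
Since $0\le n_\ell-n\le L$, we have $w_n(\theta,\cdot)\le K_D\prod_{i<\ell}w^{(i)}$.

Divide any interval of length $2^{-iD}$ into $2^D$ equal parts. The supremum of $w^{(i)}$ on one part is at most 1. By bounded distortion and a change of variable, the sum of these suprema over all the parts is at most $K\sup Z_{n_{i+1}-n_i}$. This is at most $e^{(\tau+\e)L}$, because $D_0$ is large.

Cut $V$ into two pieces, on each of which its translation modulo 1 is an ordinary translation. Sum level by level, using the first bound for $i\notin I$ and the second for $i\in I$. This gives
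\[
2^{-\e N}e^{(\tau-2\e)n}\le\nu(V)W(\theta)\le K_D\,e^{(\tau+\e)L|I|}.
\]
As $\ell L=n+O(L)$ and $\tau>0$, it follows that $|I|\ge(1-O(\e))\ell$. Here and below the constant in $O(\e)$ depends only on $\tau$ and $\be$.

\emph{Step 4: conclusion.} By Theorem~\ref{thm:inv}(3), $|U|\ge2^{(1-O(\e))N}$. By part (1) of that theorem and \eqref{eq:F1},
\[
\|F\|_s\le2^{\e N}|U|^{1/s}\,\frac{2\|F\|_1}{|U|}\le K_D\,2^{N/s}\,2^{O(\e)N}(\be\kappa)^k .
\]
Comparing with \eqref{eq:F}, we get $\tau-\e<\tau_s\le\log(\be\kappa)+C\cdot O(\e)$. Now let $\e\to0$.
\end{proof}

\begin{rmk}
The mean of $Z_n$ is $(\be\int\ph)^n$, and $Z_n(0)\ge1/K$ if $\ph(0)=1$. So for such $\ph$ the theorem gives the exact growth rate whenever every $\kappa>\int\ph$ is admissible. We shall see that this is so for all $\la$ outside a set of dimension zero.
\end{rmk}

\section{Integrability and the number of addresses}

Call a continuous $\ph:\BT\to[0,1]$ a \emph{weight} if $\ph^{-1}(1)=\{0\}$, and put
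\[
P_\ph(\xi)=\prod_{j\ge1}\ph(\la^j\xi).
\]
Take a Lipschitz $\ph_1>\ph$ uniformly close to $\ph$, and put $\psi=\min(1,\ph_1)$. We call $\psi$ a \emph{majorant} of $\ph$. It is positive and Lipschitz, $\psi(0)=1$, and for each $\de>0$ there is $\rho\in(0,1)$ such that
\begin{equation}\label{eq:rho}
\ph(t)\le\rho\,\psi(t)\quad\text{whenever }\|t\|\ge\de .
\end{equation}
If $\la$ is admissible for $\psi$, then Theorem~\ref{thm:short} and a change of variable give
\begin{equation}\label{eq:star}
\sup_{y\in\BR}\int_y^{y+\be^n}\prod_{j=1}^n\psi(\la^j\xi)\,d\xi\le e^{o(n)} .
\end{equation}

\subsection{General theory: generic parameters}

The following lemma is standard; cf.\ \cite{Ho,Sh14}.

\begin{lemma}\label{lem:E}
There is $E\subset(0,1)$ with $\dim_HE=0$ such that for $\la\notin E$:
\begin{enumerate}
\item for each $H$ there is $C$ such that, for all large $k$, we have $|Q(\la)|\ge e^{-Ck}$ for every nonzero integer polynomial $Q$ of degree at most $k$ with coefficients in $[-H,H]$;
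\item there is $\de>0$ such that, for large $n$ and $\be^{n-1}\le|\xi|\le\be^n$, at least $\de n$ indices $j\ge1$ satisfy $\|\la^j\xi\|\ge\de$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $H$ and $0<a<b<b'<1$, and write $Q(z)=z^lQ_1(z)$ with $|Q_1(0)|\ge1$. By Jensen's formula, $Q_1$ has at most $M=M(H,b')$ zeros $z_i$ in $|z|<b'$. Dividing by their Blaschke product and applying Harnack's inequality, we get $|Q_1(\la)|\ge c\prod|\la-z_i|$ on $[a,b]$, with $c>0$ independent of $Q$. So the $\la\in[a,b]$ which violate the inequality for a given $k$ are covered by $M(2H+1)^{k+1}$ intervals of length $O((e^{-C}/a)^{k/M})$. Those which violate it for infinitely many $k$ form a set of dimension $O(1/C)$. Let $C\to\infty$.

(2) By the Erd\H os--Kahane theorem \cite[Proposition~2.3]{Sh14}, outside a zero-dimensional set of $\la$ the Fourier transform of the Bernoulli convolution with probabilities $(\frac13,\frac23)$ decays like a power. Since $|\frac13+\frac23e^{2\pi it}|\ge e^{-K\|t\|^2}$, we get $\sum_{j\ge1}\|\la^j\xi\|^2\ge cn$ for large $n$. The terms with $\|\la^j\xi\|<\de$ contribute at most $\de^2n+K$, which gives the claim for small $\de$.
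\end{proof}

\begin{thm}\label{thm:generic}
Let $\ph$ be a weight, $\la\notin E$ and $\la>\int_\BT\ph$. Then $\int_\BR|\xi|^\alpha P_\ph(\xi)\,d\xi<\infty$ for some $\alpha>0$.
\end{thm}

\begin{proof}
Choose a majorant $\psi$ and a trigonometric polynomial $\Psi\ge\psi$ with $\int\Psi<\la$. Let $H$ be the degree of $\Psi$, and expand $\prod_{j<k}\Psi(\theta_j+\be^j\xi)$. Apart from the term $(\int\Psi)^k$, the frequencies are numbers $Q(\be)$ with $Q$ as in Lemma~\ref{lem:E}(1). Passing to the reciprocal polynomial, we see that $|Q(\be)|\ge e^{-Ck}$. So the mean over an interval of length $T$ is at most
\[
\Big(\int\Psi\Big)^k+\|\widehat\Psi\|_{\ell^1}^k\,e^{Ck}/T .
\]
Hence $\la$ is admissible for $\psi$. By \eqref{eq:rho}, \eqref{eq:star} and Lemma~\ref{lem:E}(2), the integral of $P_\ph$ over $\be^{n-1}\le|\xi|\le\be^n$ is at most $\rho^{\de n}e^{o(n)}$.
\end{proof}

\subsection{General theory: rational parameters}

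Let $\la=q/p$ in lowest terms, with $2\le q<p$. Put
\[
A_k(\ph)=\max_\theta\ p^{-k}\sum_{l=0}^{p^k-1}\ \prod_{j=1}^k\ph(\theta_j+l\la^j),\qquad
\kappa_\la(\ph)=\inf_kA_k(\ph)^{1/k}.
\]
Write $l=l_1+p^kl_2$ in the sum defining $A_{k+k'}$. The first $k$ factors depend only on $l_1$, and $q^kl_2$ runs through all residues modulo $p^{k'}$. Hence $A_{k+k'}\le A_kA_{k'}$, and the infimum is a limit. Averaging over $\theta$, and taking $k=1$, we also see that
\begin{equation}\label{eq:kappa}
\int_\BT\ph\ \le\ \kappa_\la(\ph)\ \le\ \max_t\frac1p\sum_{l=0}^{p-1}\ph\Big(t+\frac lp\Big).
\end{equation}

The function $\xi\mapsto w_k(\theta,\la^k\xi)$ has period $p^k$ and mean at most $A_k$. Thus every $\kappa>\kappa_\la(\ph)$ is admissible. Being an infimum of continuous functionals, $\kappa_\la$ is upper semicontinuous in the uniform norm. Consequently, \emph{if $\ph$ is a weight with $\kappa_\la(\ph)<\la$, then some majorant satisfies \eqref{eq:star}.}

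Lemma~\ref{lem:E}(2) is not known for rational $\la$, so we cannot afford the loss $e^{o(n)}$. We remove it by the plan used in \cite{CFMZ} for the $L^2$ norm: count the rounding errors of $(\la^j\xi)$, bound their number from below by the Subspace Theorem, and add randomly shifted copies to replace the length by the number of errors. We give a self-contained version for arbitrary weights.

Put
\[
c_0=\frac1{2(p+q)},\qquad B(\xi)=\{j\ge0:\|\la^j\xi\|\ge c_0\},\qquad r(\xi)=|B(\xi)| .
\]
If $\|y\|$ and $\|\la y\|$ are both less than $2c_0$, then the integers $z,z'$ nearest to $y,\la y$ satisfy $|qz-pz'|<1$. Hence $qz=pz'$ and $\|\la y\|=\la\|y\|$. So $\|\la^j\xi\|$ decreases geometrically along each run of indices outside $B(\xi)$, and
\begin{equation}\label{eq:sqrt}
\sum_{j\ge0}\|\la^j\xi\|^{1/2}\le K(r(\xi)+1).
\end{equation}

For a nonzero integer $y$ let $y^*$ be its largest positive divisor coprime to $pq$. We use the following consequence of the Subspace Theorem.

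\begin{thm}\cite[Corollary~1]{Ev}\label{thm:ev}
Fix $k\ge1$ and $\ga\in(0,1)$. There are only finitely many tuples of integers $(y_0,\dots,y_k)$ with greatest common divisor 1 and sum zero which have no vanishing proper subsum and satisfy $\prod y_i^*\le(\max|y_i|)^{1-\ga}$.
\end{thm}

From now on $\ga=\log q/(8\log p)$, and $R\ge17/\ga$ is an integer.

\begin{lemma}\label{lem:cover}
There is $\ell_0=\ell_0(R)$ such that for $\ell\ge\ell_0$ and $1\le|x|<\be$, the set $\{0\le i\le\ell:\|\be^ix\|\ge2c_0\}$ cannot be covered by $\ga R$ or fewer intervals of length $\ell/R$.
\end{lemma}

\begin{proof}
Suppose it can. Let $z_i$ be an integer nearest to $\be^ix$ and put $e_i=qz_{i+1}-pz_i$. Then $|e_i|\le p$ and
\[
q^\ell z_\ell=p^\ell z_0+\sum_{i<\ell}e_iq^ip^{\ell-1-i}.
\]
The indices with $e_i\ne0$ lie in at most $\ga R$ disjoint blocks, each of at most $L=\lfloor\ell/R\rfloor+2$ consecutive integers. Group the sum by blocks. Then $y_0=q^\ell z_\ell$ becomes a sum of at most $\ga R+1$ integers of the form
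\[
y=q^ap^bc,\qquad |c|\le M:=Lp^L,\qquad |y|\le Kp^\ell\la^a ,
\]
where $a$ is the first index of the block, and $a=0$ for the term $p^\ell z_0$.

Keep a minimal set of these terms with sum $y_0$. The resulting equation has no vanishing proper subsum. Since $|y_0|\ge p^\ell/2$, one of the retained terms has $a\le K_R$.

Write the greatest common divisor of the terms of the equation as $d_1d_2$, where $d_1$ is composed of primes dividing $p$ and $d_2$ is coprime to $p$. Then $d_1\mid z_\ell$, and the term just found shows that $d_2\le K_RM$. Divide the equation by $d_1d_2$. Let $Y$ be the largest modulus of its terms, and $\Pi$ the product of their parts coprime to $pq$. Then
\[
Y\ge\frac{q^\ell|z_\ell|}{d_1d_2},\qquad
\Pi\le\frac{|z_\ell|}{d_1}M^{\ga R+1}\le K_R\,M^{3\ga R}q^{-\ell}\,Y .
\]
Since $M^{3\ga R}=q^{3\ell/8}e^{o(\ell)}$, we have $1\le\Pi\le q^{-\ell/2}Y$ for large $\ell$. Also $Y\le Kp^\ell$. Hence $\Pi\le Y^{1-\ga}$ and $Y\ge q^{\ell/2}$, which contradicts Theorem~\ref{thm:ev} for large $\ell$.
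\end{proof}

Fix $k_0\ge1$ with $R^{k_0}\ge\ell_0$, and let $\be^n\le\xi<\be^{n+1}$. Apply the lemma to $x=\la^n\xi$ and $\ell=R^k$, where $k_0\le k\le\log_Rn$. It shows that $n-i\in B(\xi)$ for at least $\ga R-1$ indices $i\in(R^{k-1},R^k]$. Summing over $k$ and recalling that $R$ is arbitrary, we obtain
\begin{equation}\label{eq:superlog}
\frac1{\log n}\ \min_{\be^n\le\xi<\be^{n+1}}r(\xi)\longrightarrow\infty .
\end{equation}

Say that $X\subset\BR$ \emph{branches within} $J\subset\BZ$ if $\lfloor\log_\be|\xi-\xi'|\rfloor\in J$ for all $\xi,\xi'\in X$ with $|\xi-\xi'|\ge1$.

\begin{lemma}\label{lem:tree}
Let $\e>0$. For large $n$ and every $r$, the set $\{\xi\in[\be^n,\be^{n+1}):r(\xi)=r\}$ is a union of at most $e^{\e r}$ Borel sets, each of which branches within some $J\subset\{0,\dots,n\}$ with $|J|\le K_\e r$.
\end{lemma}

\begin{proof}
An \emph{interval of level $k$} is a set $I=[aR^k,(a+1)R^k)\cap\BZ$ with an integer $a\ge0$. For $k\ge k_0$, call $I$ \emph{rich} for $\xi$ if $a=0$, or if $B(\xi)$ meets at least $\ga R/2$ intervals of level $k-1$ in $I\cup(I-R^k)$.

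Suppose $j=\lfloor\log_\be|\xi-\xi'|\rfloor\in I$. Then $I$ is rich for $\xi$ or for $\xi'$. Indeed, $\|\la^i(\xi-\xi')\|\ge2c_0$ implies $i\in B(\xi)\cup B(\xi')$, so for $a\ge1$ this follows from Lemma~\ref{lem:cover} with $x=\la^j(\xi-\xi')$ and $\ell=R^k$.

Let $k_1$ be least with $R^{k_1}>n$. Let $T(\xi)$ be the tree with root $[0,R^{k_1})$ obtained by adding all rich children of each vertex, down to level $k_0$. We group the points $\xi$ according to $T(\xi)$. Suppose $T(\xi)=T(\xi')=T$ and $|\xi-\xi'|\ge1$. Then $0\le j\le n$, and descending from the root we see that the intervals of levels $k_1,\dots,k_0$ containing $j$ all belong to $T$. So the group branches within the union $J$ of the vertices of $T$ of level $k_0$.

It remains to count. The intervals which meet $B(\xi)$ form a tree with at most $r$ leaves. So at most $r/(\ga R/4-1)\le8r/(\ga R)$ of them have $\ga R/4$ or more children meeting $B(\xi)$. A rich interval with $a\ge1$ is one of these, or the right neighbour of one. By \eqref{eq:superlog}, for large $n$,
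\[
|T(\xi)|\le\frac{16r}{\ga R}+k_1+1\le\frac{17r}{\ga R}\le r .
\]
Hence $|J|\le R^{k_0}r$. The $R$-ary tree has at most $(eR)^l$ rooted subtrees with $l$ vertices, so there are at most $2(eR)^{17r/(\ga R)}$ groups. Now take $R$ large.
\end{proof}

The next lemma uses entropy averaged over translations. For a bounded random variable $Y$ put
\[
H(Y;a)=\int_0^1H(\lfloor Y/a+u\rfloor)\,du,\qquad H(Y;a|a')=H(Y;a)-H(Y;a').
\]
We need three standard facts \cite[Section~2]{Var}. First, $H(Y;a)$ is nonincreasing in $a$. Second, if $a'/a$ is an integer, then $H(Y;a|a')$ is the conditional entropy of the $a$-cell of $Y$ given its $a'$-cell, averaged over translates of the two nested grids. Third, in that case $H(Y+Y';a|a')\ge H(Y;a|a')$ for $Y'$ independent of $Y$.

\begin{lemma}\label{lem:amp}
Let $\psi$ be a majorant satisfying \eqref{eq:star}, and let $\de>0$ and $n\ge1$. Let $X\subset\BR$ be a finite $1$-separated set which branches within $J\subset\{0,\dots,n\}$. Assume that $|J|\le M$ and that $\sum_{j\ge1}\|\la^j\xi\|^{1/2}\le M$ for all $\xi\in X$. Then
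\[
\sum_{\xi\in X}P_\psi(\xi)\le K_\de\,n\,e^{\de M}.
\]
\end{lemma}

\begin{proof}
We may assume $|X|\ge2$. Put $c=-\log\psi$; this function is nonnegative and Lipschitz, and $c(0)=0$. Let $\xi$ be a random point of $X$, chosen with probabilities proportional to $P_\psi$. With $b=\log_\be2$, put
\[
\eta_Y(t)=b^{-1}H(Y;\be^t|2\be^t),\qquad\eta=\eta_\xi,\qquad
x_j=\int_{j-1}^j\eta-\BE\,c(\la^j\xi).
\]
Since $X$ is $1$-separated, $\int_0^\infty\eta=b^{-1}\int_0^bH(\xi;\be^t)\,dt\ge H(\xi)-\log2$. Therefore
\begin{equation}\label{eq:gibbs}
\log\sum_XP_\psi=H(\xi)-\sum_{j\ge1}\BE\,c(\la^j\xi)\le\log2+\sum_{j\ge1}x_j .
\end{equation}

\emph{Step 1: $\eta$ is concentrated near $J$.} Suppose $d=\operatorname{dist}(t,J)$ is large. Then $X$ splits into clusters of diameter less than $\be^{t+1-d}$, at mutual distances at least $\be^{t+d}$. A cell of length $2\be^t$ contributes to $\eta(t)$ only if its midpoint cuts a cluster. For a given cluster and a random translate of the grid, this has probability at most $K\la^d$. As $\eta$ is bounded, $\eta(t)\le K\la^{\operatorname{dist}(t,J)}$ for all $t$. Hence
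\begin{equation}\label{eq:u}
\int_n^\infty\eta\le K,\qquad \sum_{j\ge1}u_j\le KM,\quad\text{where }
u_j=\sup_{[j-1,j]}\eta^{1/2}+\BE\|\la^j\xi\|^{1/2}.
\end{equation}

\emph{Step 2: adding shifted copies.} For every bounded random variable $Y$ and integer $D\ge1$,
\begin{equation}\label{eq:free}
\int_0^D\eta_Y-\sum_{j=1}^D\BE\,c(\la^jY)\le\e_DD,
\end{equation}
where $\e_D\to0$ independently of $Y$. To see this, note that the integral is at most $H(Y;1|Q)$ with $Q=\lceil2\be^D\rceil$. Condition on a cell of length $Q$ and use Jensen's inequality. The left side of \eqref{eq:free} is then bounded by the supremum, over such cells, of
\[
\log\sum_{\Delta}\ \sup_{y\in\Delta}\ \prod_{j=1}^D\psi(\la^jy),
\]
where $\Delta$ runs over the unit subcells. This is $o(D)$ by bounded distortion and \eqref{eq:star}.

Fix an integer $a\ge0$ and put
\[
\Sigma(a,D)=\frac1D\sum_{s=a}^{a+D-1}\ \sum_{j=s+1}^{s+D}x_j,\qquad u=\sum_{j=a+1}^{a+2D}u_j .
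\]
Let $\xi_1,\dots,\xi_k$ be independent copies of $\xi$. For integers $s_i\in[a,a+D)$ put $Y=\sum_i\la^{s_i}\xi_i$. Then
\[
\eta_Y(t)\ge\max_i\eta(t+s_i)\ge\sum_i\eta(t+s_i)-\sum_{i<i'}\eta(t+s_i)^{1/2}\eta(t+s_{i'})^{1/2}.
\]
Also, for $t_1,\dots,t_k\in\BT$, singling out the largest $\|t_i\|$ gives
\[
c\Big(\sum_it_i\Big)\le\sum_ic(t_i)+K\sum_{i<i'}\|t_i\|^{1/2}\|t_{i'}\|^{1/2}.
\]
Insert both bounds in \eqref{eq:free} and average over independent uniform choices of the $s_i$. Each square root has mean at most $u/D$, so
\[
k\,\Sigma(a,D)\le\e_DD+Kk(k-1)u^2/D .
\]
Let $\de_1>0$ and take $k=\lceil\de_1D/(1+u)\rceil$. We get $\Sigma(a,D)\le(\e_D/\de_1+K\de_1)(1+u)$. Thus
\begin{equation}\label{eq:Sigma}
\Sigma(a,D)\le K\de_1(1+u)\qquad\text{for }D\ge D_0(\de_1).
\end{equation}

\emph{Step 3: summation.} Let $\Lambda(D)$ be the mean of $\sum_{j\le s}x_j$ over $D\le s<2D$. By \eqref{eq:Sigma},
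\[
\Lambda(2D)-\Lambda(D)=\Sigma(D,D)+\tfrac12\Sigma(2D,D)\le K\de_1\Big(1+\sum_{D<j\le4D}u_j\Big).
\]
We have $\Lambda(D_0)\le KD_0$, and by \eqref{eq:u}, $\sum_{j\ge1}x_j\le\Lambda(D)+K$ once $D\ge n$. Summing over $D=D_0,2D_0,4D_0,\dots$ gives
\[
\sum_{j\ge1}x_j\le KD_0+K\de_1(\log n+M).
\]
Choose $\de_1$ with $K\de_1\le\min(1,\de)$ and use \eqref{eq:gibbs}.
\end{proof}

\begin{thm}\label{thm:rational}
Let $\la=q/p$ be in lowest terms with $2\le q<p$, and let $\ph$ be a weight with $\kappa_\la(\ph)<\la$. Then $P_\ph\in L^1(\BR)$.
\end{thm}

\begin{proof}
It suffices to integrate over $\xi>0$, since $\ph(-t)$ satisfies the same hypotheses. Take a majorant $\psi$ satisfying \eqref{eq:star}, and take $\rho$ from \eqref{eq:rho} with $\de=c_0$. Then $P_\ph(\xi)\le\rho^{r(\xi)-1}P_\psi(\xi)$.

Apply Lemma~\ref{lem:tree} with $e^\e=\rho^{-1/3}$, and let $Y$ be one of the resulting sets. By \eqref{eq:sqrt}, each $X=Y\cap(t+\BZ)$ satisfies the hypotheses of Lemma~\ref{lem:amp} with $M=K_\e r$. Choose $\de$ in that lemma so that $e^{\de M}\le\rho^{-r/3}$, and integrate over $t\in[0,1)$. We get $\int_YP_\psi\le Kn\rho^{-r/3}$. Hence, for large $n$,
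\[
\int_{\be^n}^{\be^{n+1}}P_\ph\le Kn\sum_{r\ge r_n}\rho^{r/3},
\]
where $r_n$ is the minimum in \eqref{eq:superlog}. Since $r_n/\log n\to\infty$, the right side is summable in $n$.
\end{proof}

\subsection{Application: expansions with deleted digits}

Let $A\subset\BZ$ consist of $m\ge2$ digits. After an affine change of variable we may assume that $0\in A$ and $\gcd A=1$. Put $f_a(x)=\la(x+a)$ for $a\in A$. The attractor $S$ may have holes. Let $\mu$ be the law of $\sum_{j\ge1}a_j\la^j$ with independent uniform digits, and put
\[
N_n(x)=\#\{w\in A^n:x\in f_w(S)\},\qquad\Phi(t)=\frac1m\Big|\sum_{a\in A}e^{2\pi iat}\Big|,
\]
where $f_w=f_{w_1}\cdots f_{w_n}$. Then $\Phi$ is a weight and $|\widehat\mu|=P_\Phi$. We write $|S|$ for the Lebesgue measure of $S$.

\begin{thm}\label{thm:digits}
Assume one of the following:
\begin{itemize}
\item $\la\notin E$ and $\la>\int_\BT\Phi$;
\item $\la$ is rational, $\be\notin\BZ$ and $\la>\kappa_\la(\Phi)$.
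\end{itemize}
Then
\begin{enumerate}
\item $\widehat\mu\in L^1(\BR)$, so $\mu$ has a continuous density $h$;
\item every point of the nonempty open set $G=\{h>0\}\subset S$ has $2^{\aleph_0}$ addresses, and $S\setminus G$ has upper box dimension less than 1;
\item $(m\la)^{-n}N_n(x)\to|S|\,h(x)$ uniformly in $x\in\BR$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Theorems~\ref{thm:generic} and~\ref{thm:rational}.

(2) We have $\la>\int\Phi\ge\int\Phi^2=1/m$. By continuity, the identity
\begin{equation}\label{eq:refine}
h(x)=\frac1{m\la}\sum_{a\in A}h(f_a^{-1}x)
\end{equation}
holds everywhere. If $h(x)>0$, give the cylinder of each word $w$ of length $n$ the mass $h(f_w^{-1}x)/((m\la)^nh(x))$. This defines a probability measure carried by the addresses of $x$. It has no atoms, as $h$ is bounded and $m\la>1$. So $x$ has $2^{\aleph_0}$ addresses.

By \eqref{eq:refine}, $f_w(G)\subset G$ for all $w$. Hence every short interval centred in $S$ contains a subinterval of $G$ of comparable length. Thus $S\setminus G$ is porous, and its upper box dimension is less than 1, as in the proof of \cite[Lemma~3.3]{Sid}.

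(3) Let $X_n=\sum_{j\le n}a_j\la^j$, and let $\mu_n$ be its law. We claim that
\begin{equation}\label{eq:llt}
\be^n\,\BE\,F\big(\be^n(x-X_n)\big)\to h(x)\int F\quad\text{uniformly in }x
\end{equation}
whenever $F$ is the indicator of a bounded set whose boundary is null.

First let $F\in L^1$ be continuous, with $\widehat F$ supported in $[-T,T]$. The left side of \eqref{eq:llt} is then $\int\widehat F(\la^n\xi)\widehat\mu_n(\xi)e^{2\pi ix\xi}\,d\xi$. For small $\de>0$ the weight $\ph=\max(\Phi,\de)$ also satisfies our assumption, so $P_\ph\in L^1$. On $|\xi|\le T\be^n$ the product $\prod_{j>n}\ph(\la^j\xi)$ is bounded below, whence $|\widehat\mu_n|\le K_TP_\ph$ there. Dominated convergence gives \eqref{eq:llt} for such $F$.

An indicator as above lies between two such functions whose integrals are arbitrarily close: approximate the set by finite unions of intervals and use the Beurling--Selberg functions. This proves the claim. Since $\partial S\subset S\setminus G$ is null, we may take $F=1_S$, which is (3).
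\end{proof}

\begin{rmk}
Part (2) gives the conclusion of \cite[Theorem~3.5]{Sid} for these systems, whether or not there are holes. The convolution argument described in Section~1 needs $\la\ge m^{-1/2}$, whereas $\int\Phi<m^{-1/2}$ for every $A$. By \eqref{eq:kappa}, for each $\e>0$ the theorem applies to all but finitely many rationals in $[\int\Phi+\e,1)$.
\end{rmk}

Next we consider the zeros of $h$. Say that the IFS is \emph{exponentially separated} if, for some $C$ and all large $n$, we have $|f_w(0)-f_{w'}(0)|\ge e^{-Cn}$ for all distinct $w,w'\in A^n$. By \cite[Theorem~6.2 and Lemma~1.7]{Sh}, the measure $\mu$ of such a system gives each interval of length $t$ mass at most $t^{\min(1,\log m/\log\be)-o(1)}$ as $t\to0$. We apply this to subsystems, in the spirit of \cite{JR}.

\begin{prop}\label{prop:zero}
Under the assumptions of Theorem~\ref{thm:digits}, suppose the IFS is exponentially separated. If $h(x)=0$, then $N_n(x)\le e^{o(n)}$.
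\end{prop}

\begin{proof}
Put $Z=S\setminus G$, and let $\mathcal L_n$ be the set of $w\in A^n$ such that $f_w(S)$ meets $Z$. By \eqref{eq:refine}, each $f_a^{-1}$ maps zeros of $h$ to zeros of $h$. So subwords of these words are again such words, and $\chi=\lim\frac1n\log|\mathcal L_n|$ exists.

Let $N_n^*$ be the largest number of $w\in\mathcal L_n$ for which $f_w(S)$ meets a single interval of length $\la^n$. For fixed $k$ the system $\{f_w:w\in\mathcal L_k\}$ is exponentially separated, and each word of $\mathcal L_{kl}$ is a concatenation of $l$ words of $\mathcal L_k$. The bound quoted above gives $N_{kl}^*\le e^{o(l)}\max(1,|\mathcal L_k|\la^k)^l$. Since $k$ is arbitrary,
\[
N_n^*\le e^{o(n)}\max(1,e^\chi\la)^n .
\]
If $e^\chi\la>1$, then covering $Z$ requires at least $|\mathcal L_n|/N_n^*\ge\be^ne^{-o(n)}$ intervals of length $\la^n$. This contradicts Theorem~\ref{thm:digits}(2). Hence $N_n(x)\le N_n^*\le e^{o(n)}$ for $x\in Z$.
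\end{proof}

\section{Main example: two digits}

We return to $A=\{0,1\}$. Let $0=y_0<y_1<\cdots$ be the finite sums $\sum_{j\ge0}\e_j\be^j$ with $\e_j\in\{0,1\}$.

\begin{thm}\label{thm:main}
Let $\la<1$ satisfy one of the following:
\begin{itemize}
\item $\la>2/\pi$ and $\la$ lies outside the zero-dimensional set $E$;
\item $\la=q/p$ in lowest terms and $q\sin\frac\pi{2p}\ge1$. This holds for every rational $\la\ge16/25$.
\end{itemize}
Then
\begin{enumerate}
\item $\widehat\mu_\la\in L^1(\BR)$, and the density $h$ of $\mu_\la$ is continuous (H\"older continuous in the first case);
\item $h>0$ on the interior of $I_\la$, and uniformly in $x$,
\[
\frac{N_n(x)}{(2\la)^n}\longrightarrow\frac\la{1-\la}\,h(x);
\]
\item $y_{k+1}-y_k\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Here $\Phi(t)=|\cos\pi t|$ and $\int\Phi=2/\pi$, so the first case follows from Theorem~\ref{thm:generic}.

In the second case $q\ge2$ and $p\ge3$. Summing a geometric progression, we find that the function $\overline\Phi(t)=\frac1p\sum_{l<p}\Phi(t+l/p)$, which has period $1/p$, satisfies
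\[
\overline\Phi\big(\tfrac12+t\big)=\frac{\cos\pi\big(t-\frac1{2p}\big)}{p\sin\frac\pi{2p}},\qquad0\le t\le\frac1p .
\]
So $A_1(\Phi)=1/(p\sin\frac\pi{2p})\le\la$, and $\overline\Phi$ attains this value at just one point modulo $1/p$. Moreover,
\[
A_2(\Phi)=\max_{\theta_1,\theta_2}\frac1p\sum_{l=0}^{p-1}\Phi(\theta_1+l\la)\,\overline\Phi(\theta_2+l\la^2).
\]
The points $l\la^2$ are distinct modulo $1/p$, so the second factor equals $A_1$ for at most one $l$. The first factor vanishes for at most one $l$. As $p\ge3$, we get $A_2<A_1^2$. Hence $\kappa_\la(\Phi)<\la$, and Theorem~\ref{thm:digits} applies.

The quantity $p\sin\frac\pi{2p}$ increases with $p$. It equals $3/2$ for $p=3$ and $1.5628\ldots>25/16$ for $p=9$. So our condition holds if $\la\ge2/3$, and also if $\la\ge16/25$ and $p\ge9$. No fraction with $p\le8$ lies in $[16/25,2/3)$.

(2) The limit is Theorem~\ref{thm:digits}(3). The IFS is exponentially separated. In the first case this follows from Lemma~\ref{lem:E}(1), and in the second the numbers $f_w(0)$, $w\in A^n$, are distinct multiples of $p^{-n}$. In both cases $\la>2/\pi>g$. By Theorem~\ref{thm:ejk}, $N_n(x)$ grows exponentially at each interior point $x$, so $h(x)>0$ by Proposition~\ref{prop:zero}.

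(3) Fix $\e>0$ and an interval $[a,\be a]$ in the interior of $I_\la$. On this interval $h$ is bounded away from zero. By \eqref{eq:llt} with $F=1_{[0,\e]}$, for large $n$ and all $t\in[\be^na,\be^{n+1}a]$ the interval $[t-\e,t]$ contains a value of $\be^nX_n$. These values are among the $y_k$, and the ranges of $t$ cover a half-line.
\end{proof}

\begin{rmk}
In terms of the base, the gaps tend to zero for every rational $\be\in(1,25/16]$, and for all $\be\in(1,\pi/2)$ outside a set of Hausdorff dimension zero.
\end{rmk}

\begin{rmk}
Theorems~\ref{thm:generic} and~\ref{thm:rational} apply to all powers of $\Phi$. As $A_1(\Phi^2)=1/2$, for every rational $\la\in(1/2,1)$ we get $\widehat\mu_\la\in L^s(\BR)$ for some $s<2$. This sharpens the $L^2$ case of Theorem~\ref{thm:cfmz}.
\end{rmk}

\begin{rmk}
We expect that $\widehat\mu_\la\notin L^1$ for typical $\la<2/\pi$, but we have not proved it. If so, continuity for smaller parameters would have to come from cancellation in the Fourier integral.
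\end{rmk}

\end{document}
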